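\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\YES}{\mathsf{YES}}
\newcommand{\NO}{\mathsf{NO}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}

\title{On the Hardness of Learning and Minimizing DNF Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1990, Angluin proved that DNF formulas cannot be learned from polynomially many equivalence queries whose hypotheses are DNF formulas of polynomial size. We prove that this remains true when membership queries are allowed, even for randomized learners with unlimited computing time. Equivalently, DNF formulas do not have polynomial certificates. This answers a question of Hellerstein, Pillaipakkamnatt, Raghavan and Wilkins (1996). One step of the proof adapts the superconcentrator gadget that Haviv, Regev and Ta-Shma devised for quantified satisfiability.

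Quantitatively, learning $s$-term formulas on $n$ variables with $S$-term hypotheses takes $s^{\Theta(n/\log S)}$ queries, for $n^2\le s$ and $s^3\le S\le 2^{cn}$. Hypotheses of polynomial size thus force $2^{\Omega(n)}$ queries. A nearly exponential bound holds even if each variable occurs at most three times in the target. We also extend the method to DNF minimization, and show that it is $\Sigma_2$-hard to tell whether a DNF formula of size $N$ can be shrunk to size $N^\eps$ or cannot be shrunk at all.
\end{abstract}

\section{Introduction}\label{sec:intro}

In Angluin's model of exact learning~\cite{Ang88}, a learner has to identify an unknown DNF formula $g$ with $n$ variables and at most $s$ terms. A \emph{membership query} asks for the value of $g$ at a point. An \emph{equivalence query} proposes a hypothesis $h$, and is answered either by ``yes'' or by a point at which $h$ and $g$ differ. The learner is \emph{proper} if its hypotheses are DNF formulas. We write $Q(n,s,S)$ for the number of queries of both kinds that a proper learner needs if its hypotheses may have up to $S$ terms. Only queries are counted, and computation is free.

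Angluin~\cite{Ang90} gave a superpolynomial lower bound for proper learners that use equivalence queries alone. Her hard targets are monotone, and become easy once membership queries are allowed. Hellerstein, Pillaipakkamnatt, Raghavan and Wilkins~\cite{HPRW96}, and independently Heged\H{u}s~\cite{Heg95}, showed that a class can be properly learned from polynomially many queries of both kinds exactly when it has \emph{polynomial certificates}. For DNF formulas this means that whenever a function needs many more than $s$ terms, its values at polynomially many points already rule out all formulas with $s$ terms. Whether this holds was left open in~\cite{HPRW96}, and was asked again in~\cite{HR05,HKSS12}.

The strongest lower bounds that we know of are due to Hellerstein and Raghavan~\cite{HR05}. They exclude polynomially many queries when the hypotheses are barely larger than the target, with $s^{1+\eps}$ terms for some $\eps<1$. Feldman~\cite{Fel09}, extending~\cite{ABFKP08}, excluded proper learning in polynomial \emph{time} unless $\NP=\mathsf{RP}$, which does not bound the number of queries. On the positive side, Hellerstein, Kletenik, Sellie and Servedio~\cite{HKSS12} learn formulas of polynomial size properly in time $2^{\tilde O(\sqrt n)}$. Polynomially many queries suffice if the hypotheses may have depth three~\cite{BCGKT96}. Our main result answers the question in the negative, and determines the number of queries up to a constant factor in the exponent.

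\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that for all large enough $n$ and all $n^2\le s\le S\le 2^{cn}$,
\[
Q(n,s,S)\ \ge\ s^{\,cn/\log S}.
\]
If in addition $S\ge s^3$, then $Q(n,s,S)\le s^{\,12n/\log S}$. The lower bound holds for randomized learners, and the upper bound is attained by a deterministic learner that makes no membership queries.
\end{theorem}

For $s=n^2$, hypotheses of polynomial size therefore require $2^{\Omega(n)}$ queries, and polynomially many queries require hypotheses with $2^{\Omega(n)}$ terms. If the learner pays for both resources, the optimal cost is $2^{\Theta(\sqrt{n\log s})}$, provided that $\log s$ is at most a small constant times $n$. In particular, membership queries cannot improve the algorithm of~\cite{HKSS12} beyond logarithmic factors in the exponent.

We prove two further results. First, $2^{\Omega(n/\log n)}$ queries are needed with hypotheses of polynomial size even when every variable occurs at most three times in the target. Three cannot be replaced by two. Second, the method gives the optimal hardness of DNF minimization in the second level of the polynomial-time hierarchy. The problem is $\Sigma_2$-hard to approximate within $N^{1-\eps}$ on inputs of size $N$, and recognizing minimum DNF formulas is $\Pi_2$-complete.

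One step of the proof adapts a gadget of Haviv, Regev and Ta-Shma~\cite{HRT07}. They replace a variable by many duplicates that are allowed to disagree. They then attach a sparse CNF formula, whose auxiliary variables describe vertex-disjoint paths in a superconcentrator, to detect the prevailing value among the duplicates. We also take $\ell$ duplicates of one bit, and place them on the vertices of an expander. A duplicate may equal $1$ only if half of its neighbors do, or if it is reached by one of $k$ disjoint paths in a superconcentrator. As a result, each satisfying assignment is either \emph{light}, with at most $2k$ duplicates equal to $1$, or \emph{heavy}, with $\Omega(\ell)$ of them.

Our hard function is $0$ exactly on the heavy satisfying assignments. A random sample of the duplicates is very likely to reveal that a given assignment is heavy, so a small random DNF formula agrees with the function at any given point with overwhelming probability. However, a term that excludes \emph{all} heavy assignments and accepts a light one must set $\Omega(\ell)$ duplicates to $0$. Such a term is compatible with only a $2^{-\Omega(k)}$ fraction of the possible endpoints of the $k$ paths, so every exact formula is large. A teacher who answers according to this function can thus keep the learner busy for a very long time.

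Several other ingredients have precedents. Enforcing consistency with an expander goes back to Papadimitriou and Yannakakis~\cite{PY91}. The two expander arguments that we use follow Sipser and Spielman~\cite{SS96} and Upfal~\cite{Upf94}. Random terms serve as hard targets in~\cite{Ang90}, and the gap between exact and randomized certificates was studied by Aaronson~\cite{Aar08}.

Section~\ref{sec:prelim} defines the model and collects the graphs that we need. Sections~\ref{sec:lower} and~\ref{sec:upper} prove the two halves of Theorem~\ref{thm:main}. Section~\ref{sec:occ} treats targets with few occurrences of each variable, and Section~\ref{sec:min} treats minimization.

\section{Preliminaries}\label{sec:prelim}

\subsection{Learning with queries}

A \emph{term} is a conjunction of literals, and a DNF formula is a disjunction of terms. The empty term is true. Logarithms are to base $2$. A \emph{teacher} for a target $g$ is any rule that answers all queries correctly, so its only freedom is the choice of counterexamples.

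\begin{definition}
A randomized algorithm \emph{learns} a class $\mathcal C$ of functions on $\{0,1\}^n$ with $q$ queries and $S$-term hypotheses if the following holds. It makes at most $q$ queries, and each of its hypotheses is a DNF formula with at most $S$ terms. For every $g\in\mathcal C$ and every teacher for $g$, it receives the answer ``yes'' with probability at least $2/3$. The least such $q$ for the class of DNF formulas with at most $s$ terms is $Q(n,s,S)$.
\end{definition}

\begin{definition}[\cite{HPRW96}]
DNF formulas have \emph{polynomial certificates} if there are polynomials $p$ and $q$ with the following property. For every $f:\{0,1\}^n\to\{0,1\}$ that has no DNF formula with at most $p(s,n)$ terms, there is a set of at most $q(s,n)$ points on which no DNF formula with at most $s$ terms agrees with $f$.
\end{definition}

The next lemma is a randomized form of the adversary argument of~\cite{HPRW96,Heg95}.

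\begin{lemma}\label{lem:adversary}
Let $f$ be a function that has no DNF formula with at most $S$ terms. Let $g$ be a random member of a class $\mathcal C$ such that $\Pr[g(x)\ne f(x)]\le\eta$ for every point $x$. Then $f$ agrees with some member of $\mathcal C$ on every set of fewer than $1/\eta$ points, and learning $\mathcal C$ with $S$-term hypotheses takes at least $2/(3\eta)$ queries.
\end{lemma}

\begin{proof}
The first statement is a union bound. For the second, fix for each admissible hypothesis $h$ a point $x_h$ with $h(x_h)\ne f(x_h)$. Our teacher for $g$ answers $h$ by $x_h$ whenever $g(x_h)=f(x_h)$, in which case $x_h$ is indeed a counterexample. Otherwise it gives any correct answer.

Fix the coins of a learner that makes $q$ queries. Consider the run, cut off after $q$ queries, in which membership queries are answered according to $f$ and each hypothesis $h$ is answered by $x_h$. This run does not depend on $g$, involves at most $q$ points, and contains no ``yes''. With probability at least $1-q\eta$, the target $g$ agrees with $f$ at all these points, and then the actual run is the same. Averaging over the coins, there is a target on which the learner succeeds with probability at most $q\eta$. Hence $q\eta\ge 2/3$.
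\end{proof}

\subsection{Expanders and superconcentrators}

We need two families of sparse graphs. Throughout, $d=2048$.

\begin{lemma}\label{lem:expander}
For every large enough $\ell$ there is a simple $d$-regular graph on $\ell$ vertices in which every set $X$ of at most $\ell/16$ vertices spans at most $d|X|/16$ edges.
\end{lemma}

\begin{proof}
By Friedman's theorem~\cite{Fri08}, for all large $\ell$ there is a simple $d$-regular graph on $\ell$ vertices whose second largest eigenvalue is at most $2\sqrt{d-1}+1\le d/16$. Decompose the indicator vector of $X$ into a constant vector and a vector orthogonal to it. This shows that twice the number of edges inside $X$ is at most $d|X|^2/\ell+d|X|/16\le d|X|/8$.
\end{proof}

\begin{definition}
An \emph{$m$-superconcentrator} is a directed acyclic graph with $m$ inputs of indegree $0$ and $m$ other vertices, the outputs, of outdegree $0$, such that any $j$ inputs can be joined to any $j$ outputs by $j$ vertex-disjoint directed paths.
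\end{definition}

\begin{theorem}[\cite{AC04}; see also~\cite{HRT07}]\label{thm:super}
There is a constant $m_0$ such that for every $m=m_0\cdot2^i$, $i\ge0$, there is an $m$-superconcentrator with $44m+O(1)$ edges in which all indegrees and outdegrees are at most $11$.
\end{theorem}

\section{The lower bound}\label{sec:lower}

We now prove the first half of Theorem~\ref{thm:main}. The argument has three steps, and the construction is contained in the first.

\begin{description}
\item[Step 1:] We build a CNF formula $\Psi$ of linear size whose satisfying assignments are all either light or heavy, and in which light assignments can be made heavy in many ways.
\item[Step 2:] We show that the function that vanishes exactly on the heavy satisfying assignments has no small DNF formula.
\item[Step 3:] We give a small random DNF formula that is unlikely to differ from this function at any given point, and apply Lemma~\ref{lem:adversary}.
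\end{description}

\subsection{Step 1}

\subsubsection{The construction}

Let $\ell$ be large and let $1\le k\le\ell/32$. Let $G$ be the graph of Lemma~\ref{lem:expander}, with vertex set $V$ of size $\ell$. Let $H$ be an $m$-superconcentrator from Theorem~\ref{thm:super} with $\ell\le m\le2\ell$. We identify $V$ with $\ell$ of the outputs of $H$, and we fix a set $U$ of $k$ inputs of $H$.

The formula $\Psi$ has a variable $a_v$ for each $v\in V$, and a variable $e$ for each edge $e$ of $H$. We write an assignment as a pair $(A,P)$, where $A=\{v:a_v=1\}$ and $P$ is the set of edges whose variables equal $1$. A vertex $v\in V$ is \emph{supported} by $A$ if at least $d/2$ of its neighbors in $G$ belong to $A$. There are three types of clauses, of which the first two are taken from~\cite{HRT07}.

\begin{enumerate}
\item \textbf{Outdegree clauses:} For every two distinct edges $e,e'$ that leave the same vertex of $H$, we include $(\lnot e\lor\lnot e')$.

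\item \textbf{Flow clauses:} For every vertex $w\notin U$ of $H$ and every edge $e$ that leaves $w$, we include
\[
\Bigl(\lnot e\ \lor\bigvee_{e'\text{ enters }w}e'\Bigr).
\]

\item \textbf{Support clauses:} For every $v\in V$ and every set $X$ of $d/2+1$ neighbors of $v$ in $G$, we include
\[
\Bigl(\lnot a_v\ \lor\ \bigvee_{u\in X}a_u\ \lor\bigvee_{e\text{ enters }v}e\Bigr).
\]
Together, these clauses say that every vertex of $A$ is supported by $A$ or is entered by an edge of $P$.
\end{enumerate}

Both graphs have bounded degree. So there is an absolute constant $C_1$ such that $\Psi$ has at most $C_1\ell$ variables and at most $C_1\ell$ clauses, and each variable occurs at most $C_1$ times.

We call an assignment $(A,P)$ \emph{light} if $|A|\le2k$, and \emph{heavy} if $|A|>\ell/16$. No assignment is both, since $k\le\ell/32$.

\subsubsection{Completeness}

For each $K\subseteq V$ of size $k$, fix $k$ vertex-disjoint paths from $U$ to $K$ in $H$, and let $P_K$ be the set of their edges.

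\begin{claim}\label{claim:complete}
Let $K\subseteq V$ have size $k$. Then $(K,P_K)$ satisfies $\Psi$. Moreover, for every $I\subseteq V\setminus K$ with $|I|\le\ell/32$ there is a set $A$ with $K\subseteq A\subseteq V\setminus I$ such that $(A,P_K)$ is heavy and satisfies $\Psi$.
\end{claim}

\begin{proof}
The paths are disjoint and start in $U$, so $P_K$ satisfies the clauses of types (1) and (2). Every vertex of $K$ is entered by an edge of $P_K$, so $(K,P_K)$ also satisfies those of type (3).

Now start with $X=I$. As long as some vertex outside $X$ has more than $d/2$ neighbors in $X$, add it to $X$. If $I$ is empty, nothing is added. Otherwise, suppose that the process makes $|I|$ additions. At that moment $|X|=2|I|\le\ell/16$, and $X$ spans more than $d|I|/2=d|X|/4$ edges, contrary to Lemma~\ref{lem:expander}. The process therefore ends with $|X|\le\ell/16$.

Put $A=(V\setminus X)\cup K$. This set avoids $I$ and has at least $15\ell/16$ elements. By the stopping rule, every vertex of $V\setminus X$ has at least $d/2$ neighbors in $V\setminus X$, and so is supported by $A$. The remaining vertices of $A$ lie in $K$ and are entered by edges of $P_K$.
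\end{proof}

\subsubsection{Soundness}

\begin{claim}\label{claim:sound}
Every assignment that satisfies $\Psi$ is light or heavy.
\end{claim}

\begin{proof}
Let $(A,P)$ satisfy $\Psi$. A vertex $v\in A$ that is not supported by $A$ is entered by an edge of $P$. Walk backwards from $v$ along edges of $P$. By the flow clauses the walk can be continued until it reaches $U$, and it does reach $U$ because $H$ is acyclic. By the outdegree clauses, each vertex of $U$ starts just one maximal path of edges of $P$. That path contains at most one output, since outputs have outdegree $0$. Hence at most $k$ vertices of $A$ are unsupported.

Assume that the assignment is not heavy, so that $|A|\le\ell/16$. Summing degrees in the subgraph of $G$ induced by $A$, and using Lemma~\ref{lem:expander}, we get
\[
(|A|-k)\cdot\frac d2\ \le\ 2\cdot\frac{d|A|}{16}.
\]
Thus $|A|\le4k/3$, and the assignment is light.
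\end{proof}

\subsection{Step 2}

Define a Boolean function $f$ of the variables of $\Psi$ by
\[
f(A,P)=0\quad\Longleftrightarrow\quad(A,P)\text{ is heavy and satisfies }\Psi.
\]

\begin{claim}\label{claim:large}
Every DNF formula for $f$ has at least $\exp(k/32)$ terms.
\end{claim}

\begin{proof}
The assignments $(K,P_K)$ with $|K|=k$ are light, so each of them is accepted by some term. Let $\tau$ be a term of the formula that accepts one of them, say $(K,P_K)$. Let $I$ be the set of all $v$ such that $\tau$ contains $\lnot a_v$. Then $I\cap K=\emptyset$.

Suppose that $|I|\le\ell/32$, and take $A$ from Claim~\ref{claim:complete}. The assignment $(A,P_K)$ satisfies the literals $\lnot a_v$ of $\tau$ because $A$ avoids $I$. It satisfies the literals $a_v$ of $\tau$ because $A\supseteq K$. It satisfies the edge literals because $P_K$ has not changed. So $\tau$ accepts a zero of $f$, which is impossible.

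Hence $|I|>\ell/32$. The term $\tau$ can accept $(K',P_{K'})$ only if $K'$ avoids $I$, and the fraction of $k$-subsets of $V$ that avoid $I$ is at most $(1-|I|/\ell)^k\le\exp(-k/32)$. The claim follows.
\end{proof}

\subsection{Step 3}

For sets $I_1,\dots,I_M\subseteq V$, consider the DNF formula
\begin{equation}\label{eq:target}
g\ =\ \lnot\Psi\ \lor\ \bigvee_{j=1}^M\ \bigwedge_{v\in I_j}\lnot a_v,
\end{equation}
where $\lnot\Psi$ is written with one term for each clause of $\Psi$. On assignments that violate $\Psi$, both $f$ and $g$ equal $1$. By Claim~\ref{claim:sound}, the two functions can differ at $(A,P)$ in only two ways:
\begin{enumerate}
\item[(a)] the assignment is light and $A$ meets every $I_j$;
\item[(b)] the assignment is heavy and $A$ avoids some $I_j$.
\end{enumerate}

\paragraph{The parameters:} Given $n^2\le s\le S\le2^{cn}$, put $\ell=\lfloor n/C_1\rfloor$ and $k=\lceil32\log S\rceil\le33\log S$. If $c$ is small enough then $k\le\ell/512$. We regard $f$ and $g$ as functions of $n$ variables by adding unused ones. By Claim~\ref{claim:large}, $f$ has no DNF formula with at most $S$ terms.

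Let $M=\lfloor s/2\rfloor$, so that $g$ has at most $n+M\le s$ terms. Put each $v\in V$ into each $I_j$ independently with probability
\[
p=\frac{\log s}{16k}\le\frac12.
\]

\paragraph{Correctness:} Fix an assignment $(A,P)$. Suppose first that it is light. Since $1-p\ge4^{-p}$, the set $A$ avoids a given $I_j$ with probability at least $(1-p)^{2k}\ge s^{-1/4}$. So for large $n$, event (a) has probability at most
\[
\exp(-Ms^{-1/4})\le\exp(-s^{3/4}/3)\le2^{-n}.
\]
If the assignment is heavy, then event (b) has probability at most
\[
M(1-p)^{\ell/16}\le s\cdot2^{-p\ell/16}=s^{1-\ell/(256k)}\le s^{-\ell/(512k)}.
\]
Let $\eta=s^{-\ell/(512k)}$. Since $\log s\le k$ and $\ell\le n$, we have $2^{-n}\le\eta$. Thus $\Pr[g(x)\ne f(x)]\le\eta$ at every point $x$. As $\eta\le1/s\le1/4$, Lemma~\ref{lem:adversary} gives
\[
Q(n,s,S)\ \ge\ \frac2{3\eta}\ \ge\ \eta^{-1/2}\ =\ s^{\,\ell/(1024k)}\ \ge\ s^{\,cn/\log S}
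\]
for a small enough absolute constant $c$. This proves the lower bound of Theorem~\ref{thm:main}. The first part of Lemma~\ref{lem:adversary} yields the following as well.

\begin{corollary}\label{cor:cert}
For all large $n$ and all $n^2\le s\le S\le2^{cn}$, there is a function of $n$ variables that has no DNF formula with at most $S$ terms, yet on every set of at most $s^{\,cn/\log S}$ points agrees with some DNF formula with at most $s$ terms. In particular, DNF formulas do not have polynomial certificates.
\end{corollary}

The disjointness of the paths is indispensable here. Apart from the terms that come from the outdegree clauses, every term of \eqref{eq:target} has at most one positive literal. Formulas in which all terms have this form are Horn formulas up to negations, and they are properly learnable in polynomial time~\cite{AFP92}.

\section{A matching upper bound}\label{sec:upper}

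The second half of Theorem~\ref{thm:main} is proved by a variant of the halving algorithm. As in~\cite{BCGKT96}, each hypothesis is assembled from a random sample of the remaining candidates.

Let $n^2\le s$ and $s^3\le S\le2^n$, and put
\[
m=\Bigl\lfloor\frac{\log S}{\log s}\Bigr\rfloor-1,\qquad\theta=\frac{2^{-3n/m}}{2m}.
\]
Then $\log S/(3\log s)\le m\le n$ and $(n+2)s^m\le s^{m+1}\le S$. The learner maintains the set $\cV$ of functions that have a DNF formula with at most $s$ terms and agree with all counterexamples so far. For a point $x$, let $\rho(x)$ be the fraction of members of $\cV$ that accept $x$.

\begin{claim}\label{claim:hyp}
Some DNF formula $h$ with at most $S$ terms accepts every $x$ with $\rho(x)\ge1-\theta$ and rejects every $x$ with $\rho(x)\le\theta$.
\end{claim}

\begin{proof}
The conjunction of $m$ independent uniform members of $\cV$ has a DNF formula with at most $s^m$ terms. Let $h$ be the disjunction of $n+2$ independent conjunctions of this kind. If $\rho(x)\ge1-\theta$, then each conjunction rejects $x$ with probability at most $m\theta\le1/2$, so $h$ rejects $x$ with probability at most $2^{-n-2}$. If $\rho(x)\le\theta$, then $h$ accepts $x$ with probability at most $(n+2)\theta^m\le(n+2)2^{-3n}\le2^{-n-1}$. A union bound over the $2^n$ points completes the proof.
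\end{proof}

The learner finds such an $h$ by exhaustive search and proposes it. At any counterexample, more than a $\theta$ fraction of $\cV$ agrees with $h$, and all these candidates are discarded. Initially $|\cV|\le(3^n+1)^s\le4^{ns}$, and the target is never discarded. The number of queries is therefore at most
\[
1+\frac{2ns}\theta\ \le\ 5n^2s\cdot2^{3n/m}\ \le\ s^3\cdot s^{9n/\log S}\ \le\ s^{12n/\log S}.
\]
This completes the proof of Theorem~\ref{thm:main}.

\section{On the number of occurrences}\label{sec:occ}

A DNF formula is \emph{read-$r$} if each variable occurs in it at most $r$ times. Read-$2$ formulas are properly learnable in polynomial time~\cite{PR95}. For read-$3$ formulas, a superpolynomial query bound was known when the hypotheses must be read-$3$ as well~\cite{HR05}. Because the gadget of Step 1 uses each variable a constant number of times, we can allow arbitrary DNF hypotheses.

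\begin{theorem}\label{thm:read3}
There is a constant $c>0$ such that for all large $n$ and all $2\le S\le2^{cn/\log n}$, learning read-$3$ DNF formulas on $n$ variables with $S$-term hypotheses takes at least $2^{cn/\log S}$ queries.
\end{theorem}

\begin{proof}
Let $B\ge C_1+1$ be an integer constant. Put $\ell=\lfloor n/(BC_1)\rfloor$ and $k=\lceil32\log S\rceil$. If $c$ is small enough, then $\ell/(96k)\ge\log n$.

In \eqref{eq:target} take $M=2k+1$, and let $I_1,\dots,I_M$ be the partition of $V$ obtained by assigning each vertex to a uniformly random class, independently. A set of size at most $2k$ avoids one of the classes, so event (a) never occurs. Event (b) has probability at most
\[
M(1-1/M)^{\ell/16}\ \le\ n\cdot2^{-\ell/(48k)}\ \le\ 2^{-\ell/(96k)}\ =:\ \eta.
\]
Each variable occurs at most $B$ times in $g$.

We now apply the standard replacement of variables by cycles (see~\cite[Section 4]{HRT07}). Replace every variable $x$ by $B$ copies $x_1,\dots,x_B$, use a different copy for each occurrence of $x$ in $g$, and add the terms $x_i\land\lnot x_{i+1}$ for $i=1,\dots,B$, with indices modulo $B$. The resulting formula $g'$ is read-$3$ and has at most $n$ variables.

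Let $f'$ equal $1$ if the copies of some variable disagree, and let it equal $f$ of the common values otherwise. At every point, $g'$ differs from $f'$ with probability at most $\eta$. Identifying the copies of each variable turns a DNF formula for $f'$ into one for $f$, so $f'$ needs more than $S$ terms. By Lemma~\ref{lem:adversary}, the number of queries is at least $2/(3\eta)\ge2^{\ell/(192k)}\ge2^{cn/\log S}$ for small enough $c$.
\end{proof}

\section{Extension to DNF minimization}\label{sec:min}

The \emph{size} of a DNF formula is its number of occurrences of literals. Umans proved that deciding whether a given DNF formula has an equivalent one of a given size is $\Sigma_2$-complete~\cite{Uma01}. He also proved $\Sigma_2$-hardness of approximation within $N^\delta$ for a constant $\delta>0$, where $N$ is the input size~\cite{Uma99}. The dispersers of~\cite{TUZ07} give the optimal factor $N^{1-\eps}$ for related problems such as succinct set cover, but to our knowledge not for this one. Buchfuhrer and Umans~\cite{BU11} asked whether it is $\Pi_2$-complete to decide that a given representation is already of minimum size, a question that they raised for DNF formulas too. For recent completeness results on unrestricted formulas and circuits, see~\cite{Jaa26,MCSP26}. A computational version of our light-or-heavy construction settles both questions for DNF formulas.

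\begin{theorem}\label{thm:min}
For every constant $0<\eps<1$ it is $\Sigma_2$-hard, under deterministic many-one reductions, to distinguish the following two cases for a DNF formula $\Phi$ of size $N$.
\begin{description}
\item[$\YES$:] Some equivalent DNF formula has size at most $N^\eps$ and has fewer terms than $\Phi$.
\item[$\NO$:] No equivalent DNF formula has smaller size or fewer terms than $\Phi$, and $\Phi$ has at least $N^{1-\eps}$ terms.
\end{description}
\end{theorem}

So both the minimum size and the minimum number of terms are $\Sigma_2$-hard to approximate within $N^{1-\eps}$, for every $\eps>0$. Since minimality in either measure is clearly in $\Pi_2$, it is $\Pi_2$-complete.

We reduce from the complement of $\forall\exists$-3-SAT. Given a 3-CNF formula $\varphi(x,y)$ with $x\in\{0,1\}^m$, call $x$ \emph{extendable} if $\varphi(x,y)=1$ for some $y$. In $\YES$ instances some $x$ is not extendable, and in $\NO$ instances every $x$ is. Fix a constant $T$ that is a power of two with $\log T\ge3/\eps$, and put $w=\log T+1$.

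There are again three steps. The first defines the heavy assignments in terms of $\varphi$. The second takes a product of logarithmically many copies. The third bounds the size of all formulas for this product.

\subsection{Step 1}

Following the approach of~\cite{Uma99}, we encode $x$ so that few candidates are compatible with a small part of the encoding. By~\cite{NN93}, one can construct in polynomial time vectors $\xi_1,\dots,\xi_\ell\in\mathbb F_2^m$ such that
\[
\Bigl|\frac1\ell\sum_{v=1}^\ell(-1)^{\langle x,\xi_v\rangle}\Bigr|\le\frac1{2T}\qquad\text{for all }x\ne0.
\]
By repeating each vector, we may assume that $2T$ divides $\ell$. For $A\subseteq[\ell]$, let $X_A$ be the subspace of all $x$ for which $\langle x,\xi_v\rangle$ has the same value for all $v\in A$.

\begin{claim}\label{claim:list}
If $|A|>\ell/T$, then $|X_A|<4T$.
\end{claim}

\begin{proof}
Let $X$ be the subspace of $X_A$ on which the common value is $0$. It has index at most $2$. The average of $(-1)^{\langle x,\xi_v\rangle}$ over $x\in X$ is $0$ or $1$ for each $v$, and it is $1$ for $v\in A$. Averaging over $v$ as well gives $1/T<|A|/\ell\le1/|X|+1/(2T)$. Hence $|X|<2T$.
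\end{proof}

Call $A$ \emph{good} if $|A|>\ell/T$ and every $x\in X_A$ is extendable. By Claim~\ref{claim:list}, for such a large $A$ we can list $X_A$ by Gaussian elimination, so goodness can be verified in $\NP$. The Cook--Levin construction gives a 3-CNF formula $\Gamma(A,u)$ of polynomial size such that $A$ is good if and only if $\Gamma(A,u)=1$ for some $u$. As before, $A$ is represented by variables $a_1,\dots,a_\ell$.

Replace each variable $u_i$ by the parity of $w$ new variables, its \emph{shares}, and let $b$ denote the vector of all shares. Expanding each clause gives a CNF formula $\Gamma'(A,b)$ of polynomial size with at most $3w$ literals per clause. Let $\Psi(A,b)$ consist of the clauses
\[
(\lnot a_v\lor\lnot a_{v'}\lor C)\qquad\text{for all }v\ne v'\text{ and all clauses }C\text{ of }\Gamma',
\]
where repeated literals are merged and tautological clauses are dropped. Then
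\begin{equation}\label{eq:psi}
\Psi(A,b)=1\quad\Longleftrightarrow\quad|A|\le1\ \text{ or }\ \Gamma'(A,b)=1.
\end{equation}
Sets of size two are not good, so $\Psi$ has at least one clause. By repeating clauses, we may assume that their number $Z_0$ is at least $\ell$.

\subsection{Step 2}

\paragraph{The reduction:} Put $r=\lceil\log((3w+5)Z_0)\rceil$. Take $r$ copies $\Psi(A^t,b^t)$, $t=1,\dots,r$, on disjoint sets of variables. Let $D_1,\dots,D_Z$, where $Z=rZ_0$, be the terms obtained by negating all their clauses. Introduce new variables $z_1,\dots,z_Z$. For a family $\cI$ of subsets of $[\ell]$, define
\[
\Phi_\cI\ =\ \bigvee_{j=1}^Z(z_j\land D_j)\ \lor\bigvee_{I_1,\dots,I_r\in\cI}\Bigl(\bigwedge_{j=1}^Zz_j\ \land\ \bigwedge_{t=1}^r\bigwedge_{v\in I_t}\lnot a_v^t\Bigr).
\]
This formula has $Z+|\cI|^r$ terms, and its size is at most
\begin{equation}\label{eq:size}
Z(3w+3)+|\cI|^r(Z+r\ell)\ \le\ |\cI|^r\cdot r\cdot(3w+5)Z_0\ \le\ (4|\cI|)^r.
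\end{equation}

Call $\cI$ \emph{separating} if every set of size at most one avoids some member of $\cI$, and every good set meets all members of $\cI$. For every separating family, $\Phi_\cI$ computes the same function
\[
F\ =\ \bigvee_{j=1}^Z(z_j\land D_j)\ \lor\ \Bigl(\bigwedge_{j=1}^Zz_j\ \land\ \bigwedge_{t=1}^r\bigl[\,|A^t|\le1\,\bigr]\Bigr).
\]
Indeed, the only case to check is that all $z_j$ equal $1$ and all $D_j$ are false. In that case, by \eqref{eq:psi}, each $A^t$ either has size at most one or is good.

Partition $[\ell]$ into $T$ parts of equal size, and let $\cI_0$ consist of their complements. Each has $L=\ell-\ell/T$ elements. The family $\cI_0$ is separating, because a good set does not fit inside one part. The reduction outputs $\Phi=\Phi_{\cI_0}$. By \eqref{eq:size}, its size $N$ satisfies $T^r\le N\le(4T)^r$. So $N$ is polynomial in the size of $\varphi$, and $\Phi$ has at least $T^r\ge N^{1-\eps}$ terms.

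\paragraph{Completeness:} Suppose that $x^*$ is not extendable. Let $\cI_1$ consist of the two sets $\{v:\langle x^*,\xi_v\rangle=0\}$ and $\{v:\langle x^*,\xi_v\rangle=1\}$. A set of size at most one avoids one of them. A good set $A$ meets both, since otherwise $x^*\in X_A$. Hence $\Phi_{\cI_1}$ is equivalent to $\Phi$. It has fewer terms than $\Phi$, and by \eqref{eq:size} its size is at most $8^r\le T^{\eps r}\le N^\eps$.

\subsection{Step 3}

It remains to prove soundness. Assume that every $x$ is extendable, so that every set of more than $\ell/T$ elements is good. Let $\Phi'$ be any DNF formula for $F$. We find two disjoint groups of terms in $\Phi'$, one for each part of $\Phi$.

For each $j$, choose a point that satisfies $D_j$ and at which $z_j$ is the only $z$-variable equal to $1$. Let $\sigma_j$ be a term of $\Phi'$ that accepts this point. Since $F$ vanishes when all $z$-variables are $0$, the term $\sigma_j$ contains $z_j$. It contains no other positive $z$-literal. Since $Z\ge2$, fixing the $z$-variables in this way turns $F$ into $D_j$, so $\sigma_j$ contains all literals of $D_j$. Thus $\sigma_1,\dots,\sigma_Z$ are distinct, and each is at least as long as the corresponding term of $\Phi$.

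For the second group, let $\mu$ be the following distribution. All $z_j$ equal $1$, and independently for each $t$, the set $A^t$ is a uniform singleton and $b^t$ is a uniform vector. On the support of $\mu$, all $D_j$ are false and $F=1$. Write $\mu(\tau)$ for the probability that a term $\tau$ is true, and $|\tau|$ for its number of literals.

\begin{claim}\label{claim:measure}
Let $\tau$ be a term of $\Phi'$ with $\mu(\tau)>0$. Then $\tau$ contains all of $z_1,\dots,z_Z$, and
\[
\mu(\tau)\le T^{-r},\qquad|\tau|\ge\mu(\tau)\,T^r(Z+rL).
\]
\end{claim}

\begin{proof}
Fix a point $\pi$ in the support of $\mu$ that $\tau$ accepts. Changing any one $z_j$ to $0$ turns $\pi$ into a zero of $F$, so $\tau$ contains every $z_j$.

Let $\tau^t$ be the part of $\tau$ on the variables of copy $t$. Call $t$ \emph{exposed} if $\tau^t$ mentions all $w$ shares of some variable $u_i$. In that case $\mu(\tau^t)\le2^{-w}=1/(2T)$.

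Suppose that $t$ is not exposed, and let $A$ be the set of all $v$ such that $\tau^t$ does not contain $\lnot a_v^t$. We show that $|A|\le\ell/T$. Otherwise $A$ is good, so $\Gamma(A,u)=1$ for some $u$. Every $u_i$ has a share that $\tau^t$ does not mention, so there is a vector $b$ that is consistent with $\tau^t$ and has parities $u$. Then $(A,b)$ satisfies both $\tau^t$ and $\Psi$, and $|A|\ge2$. Substituting $(A,b)$ for copy $t$ of $\pi$ gives a zero of $F$ that $\tau$ accepts, a contradiction. Hence $\mu(\tau^t)\le1/T$ and $|\tau^t|\ge L$.

If $i$ copies are exposed, we conclude that
\[
\mu(\tau)\le2^{-i}T^{-r}\qquad\text{and}\qquad|\tau|\ge Z+(r-i)L.
\]
As $|\tau|\ge Z\ge L$, we have $Z+rL\le|\tau|+iL\le(1+i)|\tau|\le2^i|\tau|$. Therefore $|\tau|\ge2^{-i}(Z+rL)\ge\mu(\tau)T^r(Z+rL)$.
\end{proof}

The terms with $\mu(\tau)>0$ contain all the $z_j$, so they are different from $\sigma_1,\dots,\sigma_Z$. They cover the support of $\mu$, so their probabilities sum to at least $1$. By Claim~\ref{claim:measure} there are at least $T^r$ of them, and their total size is at least $T^r(Z+rL)$. These are exactly the number of terms and the size of the second part of $\Phi$. Thus $\Phi'$ has at least as many terms and at least as many literals as $\Phi$, which proves Theorem~\ref{thm:min}.

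\begin{thebibliography}{99}

\bibitem{Aar08} S.~Aaronson. Quantum certificate complexity. \emph{J. Comput. System Sci.} 74, 2008.

\bibitem{ABFKP08} M.~Alekhnovich, M.~Braverman, V.~Feldman, A.~Klivans, and T.~Pitassi. The complexity of properly learning simple concept classes. \emph{J. Comput. System Sci.} 74, 2008.

\bibitem{AC04} N.~Alon and M.~Capalbo. Smaller explicit superconcentrators. \emph{Internet Math.} 1, 2004.

\bibitem{Ang88} D.~Angluin. Queries and concept learning. \emph{Machine Learning} 2, 1988.

\bibitem{Ang90} D.~Angluin. Negative results for equivalence queries. \emph{Machine Learning} 5, 1990.

\bibitem{AFP92} D.~Angluin, M.~Frazier, and L.~Pitt. Learning conjunctions of Horn clauses. \emph{Machine Learning} 9, 1992.

\bibitem{BCGKT96} N.~Bshouty, R.~Cleve, R.~Gavald\`a, S.~Kannan, and C.~Tamon. Oracles and queries that are sufficient for exact learning. \emph{J. Comput. System Sci.} 52, 1996.

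\bibitem{BU11} D.~Buchfuhrer and C.~Umans. The complexity of Boolean formula minimization. \emph{J. Comput. System Sci.} 77, 2011.

\bibitem{Fel09} V.~Feldman. Hardness of approximate two-level logic minimization and PAC learning with membership queries. \emph{J. Comput. System Sci.} 75, 2009.

\bibitem{Fri08} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.

\bibitem{HRT07} I.~Haviv, O.~Regev, and A.~Ta-Shma. On the hardness of satisfiability with bounded occurrences in the polynomial-time hierarchy. \emph{Theory of Computing} 3, 2007. arXiv:1806.04080.

\bibitem{Heg95} T.~Heged\H{u}s. Generalized teaching dimensions and the query complexity of learning. In \emph{Proc. COLT}, 1995.

\bibitem{HKSS12} L.~Hellerstein, D.~Kletenik, L.~Sellie, and R.~Servedio. Tight bounds on proper equivalence query learning of DNF. In \emph{Proc. COLT}, 2012.

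\bibitem{HPRW96} L.~Hellerstein, K.~Pillaipakkamnatt, V.~Raghavan, and D.~Wilkins. How many queries are needed to learn? \emph{J. ACM} 43, 1996.

\bibitem{HR05} L.~Hellerstein and V.~Raghavan. Exact learning of DNF formulas using DNF hypotheses. \emph{J. Comput. System Sci.} 70, 2005.

\bibitem{Jaa26} R.~Jaakkola. Propositional formula minimization is $\Sigma_2^p$-complete under many-one reductions. arXiv:2610.34516.

\bibitem{NN93} J.~Naor and M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.} 22, 1993.

\bibitem{PY91} C.~Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. System Sci.} 43, 1991.

\bibitem{PR95} K.~Pillaipakkamnatt and V.~Raghavan. Read-twice DNF formulas are properly learnable. \emph{Inform. and Comput.} 122, 1995.

\bibitem{MCSP26} \emph{Search-to-decision reductions for MCSP and beyond}. arXiv:2612.43017.

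\bibitem{SS96} M.~Sipser and D.~Spielman. Expander codes. \emph{IEEE Trans. Inform. Theory} 42, 1996.

\bibitem{TUZ07} A.~Ta-Shma, C.~Umans, and D.~Zuckerman. Lossless condensers, unbalanced expanders, and extractors. \emph{Combinatorica} 27, 2007.

\bibitem{Uma99} C.~Umans. Hardness of approximating $\Sigma_2^p$ minimization problems. In \emph{Proc. FOCS}, 1999.

\bibitem{Uma01} C.~Umans. The minimum equivalent DNF problem and shortest implicants. \emph{J. Comput. System Sci.} 63, 2001.

\bibitem{Upf94} E.~Upfal. Tolerating a linear number of faults in networks of bounded degree. \emph{Inform. and Comput.} 115, 1994.

\end{thebibliography}

\end{document}
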